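\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\ts}{\mathsf t}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Uniqueness and non-uniqueness for wave equations]{Inverse problems for wave equations on Lorentzian manifolds: arbitrary nonlinearities and a linear counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\square_gu+H(x,u)=f$ on a globally hyperbolic manifold of dimension at least three, with $H$ smooth and $H(x,0)=0$. We prove that the source-to-solution map near a time-like curve determines the space-time and $H$, up to the conformal gauge, in the causal diamond of the curve and for all real values of $u$. The only hypothesis on $H$ is that $H(x,\cdot)$ is not linear for a dense set of $x$. We also prove that this hypothesis cannot be removed: two smooth metrics, arbitrarily close to the Minkowski metric and not conformal in the diamond, can have the same source-to-solution map for the linear wave equation.
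\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The inverse problem}
We study how much of a semilinear wave equation can be recovered from measurements near one observer. Let $(M,g)$ be a time oriented globally hyperbolic manifold of dimension $1+n$, $n\ge2$, and signature $(-,+,\dots,+)$. We write $M=\R\times\Sigma$ with space-like Cauchy slices \cite{BS}, and use the standard notation $\ll$, $\le$, $I^\pm$, $J^\pm$ for the causal relations.

Let $\hat\mu:[-1,1]\to M$ be a future pointing time-like curve, $p_\pm=\hat\mu(\pm1)$, and let $V$ be a connected, relatively compact open neighborhood of the curve. The causal diamond is
\[
D=I^+(p_-)\cap I^-(p_+).
\]
Fix $T_0$ with $\overline V\subset\{t<T_0\}$ and put $M_0=\{t\le T_0\}$. For a real $H\in C^\infty(M\times\R)$ with $H(x,0)=0$, consider
\begin{equation}\label{eq}
\square_gu+H(x,u)=f\ \text{ on }M_0,\qquad u=0\ \text{ outside }J^+(\supp f),
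\end{equation}
where $\square_g$ is the Laplace--Beltrami operator. Any potential is included in $H$. Let $\mathcal S$ be the set of real $f\in C_0^\infty(V)$ for which \eqref{eq} has a smooth solution $u_f$. This solution is unique, and $\mathcal S$ contains all small sources. The source-to-solution map is $L(f)=u_f|_V$, $f\in\mathcal S$. We ask whether $L$ determines $g$ and $H$ over $D$.

\subsection{Determination of the metric and of $H$}
Kurylev, Lassas and Uhlmann \cite{KLU} recovered the conformal class of $g$ for quadratic $H$ in dimension four. Lassas, Uhlmann and Wang \cite[Theorem 1.2]{LUW} treated, in the same dimension, functions $H=O(z^2)$ having a nonzero Taylor coefficient in $z$ at every point of $D$. They recovered the conformal class and, up to gauge, the coefficients of order at least four. They obtained only partial information at orders two and three, and left the linear term open.

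For power nonlinearities, the conformal class was later recovered in all dimensions \cite{FLO}, and a potential was recovered on a known manifold \cite{FO,LLPT}. Boundary data were treated in \cite{HUZ1,HUZ2}. S\'a Barreto and Stefanov \cite{SS} used transmitted waves of amplitude one to study general nonlinearities in Minkowski space. The strongest result on $H$ that we know for the present data is that of Chen, Lu and Zhang \cite{CLZ}. They determine $H$, with its linear part, when the metric is known, $n=3$, null geodesics have no cut points, and $H(x,\cdot)$ is analytic and nonlinear for every $x$.

Our first theorem removes all of these restrictions.

\begin{theorem}\label{main}
For $j=1,2$, let $M^{(j)},g^{(j)},H^{(j)},\hat\mu^{(j)},V^{(j)}$ be as above. Assume that $H^{(j)}(x,\cdot)$ is not a linear function for a dense set of $x\in D^{(j)}$. Let $\Phi:V^{(1)}\to V^{(2)}$ be a diffeomorphism with $\Phi(p^{(1)}_\pm)=p^{(2)}_\pm$ such that
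\begin{equation}\label{data}
L^{(1)}(\Phi^*f)=\Phi^*L^{(2)}(f)
\end{equation}
whenever both sides are defined. Then there are a diffeomorphism $\Psi:D^{(1)}\to D^{(2)}$ and a positive $\varphi\in C^\infty(D^{(1)})$, with $\Psi=\Phi$ and $\varphi=1$ near $\hat\mu^{(1)}((-1,1))$, such that
\begin{align}
g^{(1)}&=\varphi^{\frac4{n-1}}\Psi^*g^{(2)},\label{conf}\\
H^{(1)}(x,z)&=\varphi^{-\frac{n+3}{n-1}}\Big(H^{(2)}(\Psi(x),\varphi z)+z\,\square_{\Psi^*g^{(2)}}\varphi\Big)\label{gauge}
\end{align}
for all $(x,z)\in D^{(1)}\times\R$.
\end{theorem}

These identities say that $u^{(2)}\circ\Psi=\varphi u^{(1)}$ transforms one equation into the other. Such a transformation preserves the measurements on the set where $\Psi=\Phi$ and $\varphi=1$, so no stronger conclusion is possible. No growth or sign condition is imposed on $H$, and large solutions may blow up.

For small sources, which are the data of \cite{LUW}, we have the following.

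\begin{theorem}\label{small}
In the same setting, assume \eqref{data} only for $f$ small in some $C^m$ norm. Assume that, for a dense set of $x\in D^{(j)}$, the function $H^{(j)}(x,\cdot)$ is not linear on any neighborhood of $0$. Then the conclusion of Theorem \ref{main} holds, with \eqref{gauge} valid in a neighborhood of $D^{(1)}\times\{0\}$.
\end{theorem}

For $n=3$ this gives $\p_z^kH^{(1)}(x,0)=\varphi^{k-3}\p_z^kH^{(2)}(\Psi(x),0)$ for every $k\ge2$. It also applies to $H=e^{-1/z^2}$, whose Taylor series vanishes.

\subsection{Examples when the conformal class cannot be determined}
One would like Theorem \ref{main} to hold with no hypothesis on $H$. This would include the linear problem, whose version for a potential is stated as open in \cite{FO}. We show that the linear statement is false. Write the points of $\R^{1+n}$ as $(t,y,s)$ with $y\in\R^{n-1}$, and let $g_0$ be the Minkowski metric.

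\begin{theorem}\label{counter}
Let $n\ge2$, $R\ge10$, $k\ge2$, $\eta_0>0$ and $V=\{t^2+|y|^2+s^2<R^2,\ s<0\}$.
\begin{enumerate}
\item There are smooth globally hyperbolic metrics $g^{(1)},g^{(2)}$ on $\R^{1+n}$, equal on $V$ and with $\|g^{(j)}-g_0\|_{C^k}<\eta_0$, such that the equations $\square_{g^{(j)}}u=f$ have the same source-to-solution map on $V$. The metric $g^{(1)}$ is conformally flat, while $g^{(2)}$ is not conformally flat near some point $(0,0,s)$ with $3<s<4$.
\item There are smooth real potentials $q^{(1)},q^{(2)}$, vanishing for $s\le0$, with $\|q^{(j)}\|_{C^k}<\eta_0$ and $q^{(1)}(0,0,\frac32)\ne q^{(2)}(0,0,\frac32)$, such that the equations $(\square_{g_0}+q^{(j)})u=f$ have the same source-to-solution map on $V$.
\end{enumerate}
\end{theorem}

Take for $\hat\mu$ the geodesic with $\hat\mu(0)=(0,0,-1)$ and initial velocity $6\p_t$. For small $\eta_0$ it lies in $V$, and the points named in the theorem lie in its diamond.

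This distinguishes our examples from those of Oksanen and Sarkkinen \cite{OS}, which change the metric in a causally inaccessible region. The partial data examples of Liimatainen and Oksanen \cite{LO} are conformal rescalings. By contrast, full Cauchy data determine small perturbations of the Minkowski metric \cite{ORS}, and uniqueness from one boundary patch has been announced for smooth Riemannian metrics \cite{OAI}. We do not know whether one of our two metrics can be $g_0$ itself. Nor do we claim that the density hypothesis is necessary for each individual equation.

\subsection{Outline of the paper}
Section \ref{prel} contains preliminaries, and Section \ref{inter} computes the interaction of three Gaussian beams. The use of three waves and of truncated ray integrals comes from \cite{CLOP,FO,FLO}. The division into cubic and quadratic cases is as in \cite{CLZ}. We apply these tools at every background solution, in the spirit of Isakov \cite{Is}.

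In Section \ref{inv} we construct $\Psi$, using earliest arrival times as in \cite{KLU}, and then recover $H$. All values of $u$ are reached by focusing waves, which behave linearly as in the subcritical case of G\'erard \cite{Ge}.

Section \ref{cex} constructs the counterexamples. It uses layers accumulating at a hypersurface, as do the counterexamples to unique continuation \cite{Al,AB}. It removes errors by products of fast oscillations, as in Nash's iteration \cite{Na}. Section \ref{pf} completes the proofs.

\section{Wave equations on Lorentzian manifolds}\label{prel}
\subsection{Linearization at a solution}
Let $f\in\mathcal S$ and let $f_1,f_2,f_3\in C_0^\infty(V)$ be real. By energy estimates and the implicit function theorem, $f+\sum\epsilon_if_i\in\mathcal S$ for small $\epsilon_i$, and the solution is smooth in the $\epsilon_i$. Put
\[
q=\p_zH(x,u_f),\qquad a=\p_z^2H(x,u_f),\qquad b=\p_z^3H(x,u_f),
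\]
adding a subscript $f$ when needed. Let $G$ be the retarded inverse of $\square_g+q$. Let $v_i=Gf_i$, and let $v_0$ be the advanced solution with source $f_0\in C_0^\infty(V)$. Differentiating \eqref{eq} shows that $L$ determines $v_i|_V$ and
\begin{equation}\label{I}
\I=-\int f_0\,\p_{\epsilon_1}\p_{\epsilon_2}\p_{\epsilon_3}u\big|_{\epsilon=0}\,dV_g
=\int\Big(bv_0v_1v_2v_3-\sum_{\rm cyclic}av_0v_1G(av_2v_3)\Big)dV_g.
\end{equation}
The sum is over the cyclic permutations of $1,2,3$. By multilinearity, complex $f_i$ are allowed.

Now take two equations as in Theorem \ref{main} or \ref{small}, and identify $V^{(1)}$ with $V^{(2)}$ by $\Phi$. Call a set $\U\subset\mathcal S^{(1)}\cap\mathcal S^{(2)}$ \emph{admissible} if it is star-shaped about $0\in\U$, it meets each finite dimensional subspace in an open set, and $L^{(1)}=L^{(2)}$ on it. Let $f\in\U$ and $v\in C_0^\infty(V)$. The source $(\square_{g^{(1)}}+q^{(1)})v$ produces $v$ in the first linearized equation, so it produces $v$ on $V$ in the second. Hence
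\begin{equation}\label{onV}
g^{(1)}=g^{(2)},\qquad q^{(1)}_f=q^{(2)}_f\qquad\text{on }V.
\end{equation}
Thus $\hat\mu=\hat\mu^{(1)}$ is a time-like curve from $p_-$ to $p_+$ in both manifolds, and the time orientations agree on $V$.

Write $p\ll_Vp'$ if a future time-like curve in $V$ joins $p$ to $p'$. Until the end of Section \ref{inv}, we replace $V$ by the open set $\{p:p_-\ll_Vp\ll_Vp_+\}$ and use only sources supported there. Then $\hat\mu((-1,1))\subset V\subset D^{(j)}$.

\subsection{Lorentzian geometry}
We use the following facts on globally hyperbolic manifolds \cite[Chapters 3, 4 and 9]{BEE}. A causal curve that is not a null pregeodesic has chronologically related ends. Distinct points that are causally but not chronologically related are joined by an achronal null geodesic. Limits of achronal null segments are achronal.

Call a null geodesic segment \emph{regular} if it extends at both ends to an achronal segment. Short segments are regular. An achronal segment becomes regular when it is shortened at either end. Regularity is stable under small perturbations. A regular segment has no conjugate points and is the only causal curve between its ends.

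A \emph{ray} is a future null vector $w$ with base point $\pi(w)\in V$. Its geodesic is denoted by $\gamma_w$. We call $w$ \emph{incoming at} $x$ if $x=\gamma_w(r)$ with $r>0$ and $\gamma_w|_{[0,r]}$ is regular. \emph{Outgoing} rays are defined in the same way, with $r<0$. Two distinct geodesics cannot both be incoming at two different points. We write $w^\pm=\dot\gamma_w(\pm\epsilon)$ with $\epsilon>0$ small.

\begin{lemma}\label{rays}
Let $x\in D$, $p\in V\cup\{p_-\}$ and $p\ll x$. There is a ray $w$ incoming at $x$ with $p\ll_V\pi(w)$. The time reversed statement also holds.
\end{lemma}
\begin{proof}
Follow a time-like curve in $V$ from $p$ to $p_+$, and let $p'$ be its last point in $J^-(x)$. Then $p'\ne p,p_+$. If $p'=x$, take a short null segment ending at $x$. Otherwise, slightly shorten the achronal geodesic from $p'$ to $x$ at $p'$.
\end{proof}

Put $\ts(x)=\inf\{r:x\le\hat\mu(r)\}$. This function is continuous on $J^+(p_-)\cap J^-(p_+)$ and nondecreasing along future causal curves. For $x\in D$, we have $x\ll\hat\mu(r)$ if and only if $\ts(x)<r$.

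\subsection{Gaussian beams}
We recall the construction of \cite{Ra}; see also \cite{FO}. Let $w$ be a ray and $\kappa\in\R\setminus0$. Along any compact piece of $\gamma=\gamma_w$ there are a phase $\phi$ and an amplitude $A\sim\sum h^kA_k$, supported near $\gamma$, such that
\[
(\square_g+q)(e^{i\phi/h}A)=O(h^\infty),\qquad \im\phi\ge c\,\mathrm{dist}(\cdot,\gamma)^2,
\]
and $\phi=0$, $d\phi=\kappa\dot\gamma^\flat$, $A_0\ne0$ on $\gamma$. Their Taylor coefficients along $\gamma$ solve ordinary differential equations. So by \eqref{onV} we may use the same beam near $\pi(w)$ in both manifolds.

The functions $\phi$ and $A_0$ do not depend on $q$, while $i(2\nabla\phi\cdot\nabla+\square_g\phi)A_1=-(\square_g+q)A_0$ along $\gamma$. For one metric and two potentials we therefore have
\begin{equation}\label{A1}
A_1^{(1)}-A_1^{(2)}=\frac{i}{2\kappa}A_0\int_0^r(q^{(1)}-q^{(2)})(\gamma(r'))\,dr'\qquad\text{at }\gamma(r).
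\end{equation}
Let $\theta$ be a cutoff that changes from $0$ to $1$ just after $\pi(w)$. The source $[\square_g,\theta](e^{i\phi/h}A)$ is supported in $V$, and by energy estimates its retarded solution is $\theta e^{i\phi/h}A+O(h^\infty)$. We use such waves for $v_1,v_2,v_3$, and their time reversals for $v_0$.

The wave is $O(h^\infty)$ near points off $\gamma([0,\infty))$, and it has size one on $\gamma$ where $\theta=1$. Since $v_i|_V$ is known, we obtain:
\begin{equation}\label{same}
\text{two rays lie on the same geodesic in $M^{(1)}$ if and only if they do in $M^{(2)}$.}
\end{equation}

\section{Analysis of the interaction of three waves}\label{inter}
Let $w_0,\dots,w_3$ be rays on distinct geodesics $\gamma_0,\dots,\gamma_3$. Let $v_i$ be the corresponding beams, with parameters $\kappa_i$ and phases $\phi_i$. A \emph{common point} is a point of $\gamma_0((-\infty,0])$ that lies on $\gamma_i([0,\infty))$ for each of the other rays under consideration.

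\begin{lemma}\label{three}
\begin{enumerate}
\item If there is no common point, then $\I=O(h^\infty)$.
\item Let $w_0$ be outgoing and $w_1,w_2,w_3$ incoming at $x=\gamma_i(r_i)$. Suppose that the covectors $\xi_i=\kappa_i\dot\gamma_i(r_i)^\flat$ add up to zero. There are nonzero numbers $C_*,S$, independent of $q,a,b$, such that
\[
\I=h^{\frac{n+1}2}\big(C_*b(x)+O(h)\big).
\]
If $b=0$ near $x$, then $\I=h^{\frac{n+5}2}\big(C_*Sa(x)^2+O(h)\big)$.
\item In the situation of {\rm(2)}, let two equations have the same metric, the same $q|_V$ and the same $\I$. Suppose that near $x$ either $b^{(1)}=b^{(2)}\ne0$, or $b^{(1)}=b^{(2)}=0$ and $a^{(1)}=\pm a^{(2)}\ne0$. Then
\begin{equation}\label{broken}
\sum_{i=0}^3\kappa_i^{-1}\mathcal J_i=0,\qquad \mathcal J_i=\int_0^{r_i}(q^{(1)}-q^{(2)})(\gamma_i(r))\,dr.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The integration in \eqref{I} is over a compact set, in which $\gamma_2$ and $\gamma_3$ meet finitely often. At each intersection, $\psi=\phi_2+\phi_3$ satisfies $g(d\psi,d\psi)\ne0$, since two non-parallel null covectors are not orthogonal. Away from these points $v_2v_3=O(h^\infty)$. Near them we solve the equation to all orders by repeated division by $g(d\psi,d\psi)$. Energy estimates then give
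\[
G(av_2v_3)=h^2e^{i\psi/h}B+O(h^\infty),
\]
where $B\sim\sum h^kB_k$ is supported as close to the intersections as we please. The leading term of $G(av_2v_3)$ is $-h^2av_2v_3/g(d\psi,d\psi)$. The potential enters $B_0$ and $B_1$ only through the amplitudes of $v_2$ and $v_3$. Thus only neighborhoods of common points contribute to $\I$, which proves (1).

In (2), $x$ is the only common point. An earlier one would give a second causal curve between two points of the regular segment of $\gamma_1$. A later one would do the same for $\gamma_0$. The phase $\sum\phi_i$ and its differential vanish at $x$, and its imaginary part has positive definite Hessian there. Stationary phase \cite[Theorem 7.7.5]{Ho} gives both expansions, with
\[
S=\frac1{S_{12}}+\frac1{S_{13}}+\frac1{S_{23}},\qquad S_{ik}=2g(\xi_i,\xi_k)\ne0.
\]
Since $S_{12}+S_{13}+S_{23}=g(\xi_0,\xi_0)=0$, we have
\[
S=-\frac{S_{12}^2+S_{13}^2+S_{23}^2}{2S_{12}S_{13}S_{23}}\ne0.
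\]

For (3), subtract the two integrals before applying stationary phase. In the first case the terms containing $a$ are two orders smaller than those containing $b$. In both cases the leading amplitudes cancel, and at the next order only the differences \eqref{A1} remain. So $\I^{(1)}-\I^{(2)}$ equals the nonzero leading term in (2) times $\frac{ih}2\sum\kappa_i^{-1}\mathcal J_i+O(h^2)$.
\end{proof}

\section{Solution of the inverse problem}\label{inv}
We prove a statement that covers both large and small sources.

\begin{theorem}\label{gen}
Let $\U$ be admissible. Assume for $j=1,2$ that
\begin{equation}\label{N}
\{x\in D^{(j)}:a_f^{(j)}(x)\ne0\text{ for some }f\in\U\}\quad\text{is dense in }D^{(j)}.
\end{equation}
Then there are $\Psi$ and $\varphi$, with $\Psi=\mathrm{id}$ and $\varphi=1$ on $V$, such that \eqref{conf} holds and \eqref{gauge} holds at all points $(x,u_f^{(1)}(x))$ with $x\in D^{(1)}$, $f\in\U$.
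\end{theorem}

\subsection{Determination of the conformal class}
\begin{lemma}\label{transfer}
Let $w_1,w_2$ be incoming and $w_0$ outgoing at $x\in D^{(1)}$. Then the three rays have a common point in $M^{(2)}$. In particular, if $\ts(x)<r$, then $\gamma^{(2)}_{w_1}([0,\infty))$ and $\gamma^{(2)}_{w_2}([0,\infty))$ meet at a point where $\ts<r$. The same holds with the manifolds interchanged.
\end{lemma}
\begin{proof}
Suppose first that the three directions at $x$ are distinct. Suppose also that, for some $f\in\U$, either $b_f^{(1)}(x)\ne0$, or $b_f^{(1)}=0$ near $x$ and $a_f^{(1)}(x)\ne0$. The null directions in the span of the three directions form a circle. Choose a fourth one close to that of $w_1$. It belongs to an incoming ray $w_3$.

Any three of the four directions are independent, so they satisfy a linear relation with all coefficients $\kappa_i\ne0$. By Lemma \ref{three}(2), $\I$ is not $O(h^\infty)$. By \eqref{same} and Lemma \ref{three}(1), there is a common point in $M^{(2)}$.

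By \eqref{N} and the stability of regular segments, every configuration is a limit of such configurations. The common points stay in the compact set $J^+(p_-)\cap J^-(p_+)$, so we may pass to the limit. For the second claim, use Lemma \ref{rays} to choose $w_0$ with $\pi(w_0)\ll_V\hat\mu(r)$.
\end{proof}

\begin{prop}\label{geom}
There is a conformal diffeomorphism $\Psi:D^{(1)}\to D^{(2)}$ equal to the identity on $V$.
\end{prop}
\begin{proof}
\textbf{Step 1:} \emph{If $w$ is incoming at $x\in D^{(1)}$ and $\ts(\gamma_w^{(2)}(r))<\ts(x)$, $r>0$, then $\gamma^{(2)}_w|_{[0,r]}$ is achronal.}

Otherwise, take $\tilde y$ on this segment just beyond the cut point. Then $w^+$ is incoming at $\tilde y$, and $\pi(w)\ll\tilde y$. Lemma \ref{rays} gives $w'$ incoming at $\tilde y$ with $\pi(w)\ll_V\pi(w')$. By Lemma \ref{transfer}, there is $y\in\gamma^{(1)}_w([0,\infty))$ with $y\ge\pi(w')\gg\pi(w)$ and $\ts(y)<\ts(x)$. So $y$ precedes $x$ on $\gamma_w^{(1)}$, which contradicts achronality.

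\textbf{Step 2:} \emph{For each $x\in D^{(1)}$ there is a unique $\Psi(x)\in D^{(2)}$ such that every ray incoming at $x$ is incoming at $\Psi(x)$.}

Uniqueness follows from \eqref{same}, because two distinct geodesics cannot both be incoming at two points.

For existence, assume first that $x\notin\hat\mu$, and put $r_0=\ts(x)$. Shorten the achronal geodesic from $x$ to $\hat\mu(r_0)$. This gives an outgoing ray $w_0$ whose continuation reaches $\hat\mu(r_0)$ within $V$. Let $w_1,w_2$ be incoming at $x$, with the three directions at $x$ distinct. Let $\tilde x$ be a common point of $w_0,w_1^+,w_2^+$ in $M^{(2)}$. Then $\ts(\tilde x)\le r_0$.

Suppose $\ts(\tilde x)<r_0$. Step 1, applied to $w_i^-$, shows that $w_1,w_2$ are incoming at $\tilde x$. By Lemma \ref{transfer}, their geodesics in $M^{(1)}$ meet at a point where $\ts<r_0$. This point precedes $x$, contrary to regularity. Hence $\ts(\tilde x)=r_0$.

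Every point of $\gamma^{(2)}_{w_1}$ before $\tilde x$ is joined to $\hat\mu(r_0)$ by a broken null geodesic, by \eqref{same}. So $\tilde x$ is the first point of $\gamma_{w_1}^{(2)}$ where $\ts\ge r_0$. The same is true for $w_2$. Thus $\tilde x$ does not depend on $w_1$ or $w_2$.

By Step 1 and a limit, every ray $w$ incoming at $x$ reaches $\tilde x$ along an achronal segment. The limit also covers the direction of $w_0$. Applying this to $w^+$ and $w^-$ shows that $w$ is incoming at $\tilde x$. We set $\Psi(x)=\tilde x$, and note that $\ts(\Psi(x))=\ts(x)$.

Now let $x_k\to x$, where $x\in D^{(1)}$ is arbitrary and $\Psi(x_k)$ is already defined. Let $\tilde x$ be a limit point of $\Psi(x_k)$. Each ray incoming at $x$ is a limit of rays incoming at $x_k$, so it reaches $\tilde x$ along an achronal segment. As before, it is incoming at $\tilde x$. Also $\ts(\tilde x)=\ts(x)<1$, so $\tilde x\in D^{(2)}$. This defines $\Psi$ on $\hat\mu$, and the same argument proves that $\Psi$ is continuous.

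\textbf{Step 3:} Interchanging the manifolds gives a map which, by uniqueness, is the inverse of $\Psi$. Short rays show that $\Psi=\mathrm{id}$ on $V$.

Let $w$ be incoming at $x$, and let $\nu$ be a short time-like curve in $V$ through $\pi(w)$. There are no conjugate points, so the light cones issuing from $\nu$ foliate a neighborhood of $x$. They are the level sets of the smooth function
\[
\phi_w^{(1)}(x')=\max\{r:\nu(r)\le x'\}.
\]
Its differential at $x$ is a nonzero multiple of $\dot\gamma_w^\flat$. Define $\phi_w^{(2)}$ near $\Psi(x)$ in the same way. By Step 2, $\phi^{(1)}_w=\phi^{(2)}_w\circ\Psi$.

The incoming rays fill an open set of null directions, so $n+1$ of the functions $\phi^{(2)}_w$ are coordinates at $\Psi(x)$. Hence $\Psi$ is smooth, and by symmetry so is its inverse. Finally, $d\Psi^T$ maps an open piece of the null cone into the null cone. Since $n\ge2$, it is conformal.
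\end{proof}

\subsection{Determination of the nonlinearity}
\begin{proof}[Proof of Theorem \ref{gen}]
Define $\varphi$ by \eqref{conf}. By \eqref{onV}, $\varphi=1$ on $V$. For $\tilde g=\Psi^*g^{(2)}$ we have
\[
\square_{g^{(1)}}u=\varphi^{-\frac{n+3}{n-1}}\big(\square_{\tilde g}(\varphi u)-u\,\square_{\tilde g}\varphi\big).
\]
So $\varphi^{-1}\Psi^*u_f^{(2)}$ solves an equation on $D=D^{(1)}$ with metric $g^{(1)}$, whose nonlinearity is the right side of \eqref{gauge}. The diamond is causally convex and contains $V$. We may therefore assume that both equations have the same metric on $D$, and we must show that $H^{(1)}=H^{(2)}$ on the graphs of the solutions.

\textbf{Step 1:} Fix $f\in\U$. Lemma \ref{three}(2) gives $b^{(1)}=b^{(2)}=b$ on $D$, and $(a^{(1)})^2=(a^{(2)})^2$ in the interior of $\{b=0\}$. Hence \eqref{broken} holds at every point $x$ of the open set
\[
\mathcal A=\{b\ne0\}\cup\big(\mathrm{int}\{b=0\}\cap\{a^{(1)}\ne0\}\big).
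\]
Choose an outgoing ray $w_0$ and an incoming ray $w_1$ at $x$ with different directions. In a suitable orthonormal frame, after scaling, the directions are $(1,-1,0,\dots)$ and $(1,1,0,\dots)$. Take $w_2,w_3$ with directions $(1,\cos\vartheta,\pm\sin\vartheta,0,\dots)$. The linear relation has
\[
\kappa_0=\cos\vartheta-1,\qquad\kappa_1=-1-\cos\vartheta,\qquad\kappa_2=\kappa_3=1.
\]
Multiplying \eqref{broken} by $\kappa_0$ and letting $\vartheta\to0$ gives $\mathcal J_0=0$. Moving $x$ along $\gamma_0$ and differentiating gives $q^{(1)}=q^{(2)}$ on $\mathcal A$. The closure of $\mathcal A$ contains $\{a^{(j)}\ne0\}$ for both $j$. Therefore
\begin{equation}\label{alt}
q_f^{(1)}(x)\ne q_f^{(2)}(x)\quad\Longrightarrow\quad a_f^{(1)}(x)=a_f^{(2)}(x)=0.
\end{equation}

\textbf{Step 2:} Fix $x$ and put $\Delta(f)=q_f^{(1)}(x)-q_f^{(2)}(x)$. For $0\le r\le1$,
\[
\p_r\Delta(rf)=a^{(1)}_{rf}(x)\,\p_ru^{(1)}_{rf}(x)-a^{(2)}_{rf}(x)\,\p_ru^{(2)}_{rf}(x).
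\]
By \eqref{alt}, $\Delta\,\p_r\Delta=0$. Thus $\Delta$ is constant on $\U$. If $x$ is in the dense set \eqref{N}, the constant is zero, again by \eqref{alt}.

By continuity, $q_f^{(1)}=q_f^{(2)}$ on $D$ for every $f\in\U$. So the functions $\p_ru^{(j)}_{rf}$ solve the same linear problem. Integrating in $r$ gives $u_f^{(1)}=u_f^{(2)}$ on $D$. Subtracting the two equations finishes the proof.
\end{proof}

\subsection{Focusing waves}
\begin{prop}\label{focus}
For every $x\in D^{(1)}$ and $z\in\R$ there is $f\in C_0^\infty(V)$ such that $u_f^{(1)}(x)=z$ and $rf\in\mathcal S^{(1)}\cap\mathcal S^{(2)}$ for $0\le r\le1$.
\end{prop}
\begin{proof}
Let $E$ be the advanced fundamental solution of $\square_{g^{(1)}}$ with pole $x$. Away from $x$, it is a classical Lagrangian distribution of order $\frac{n+1}4-\frac32$ on the backward flow-out of the null covectors at $x$, with nowhere vanishing principal symbol \cite{MU}. Near the base point of a ray incoming at $x$, this Lagrangian is the conormal bundle of a null hypersurface $\{\rho=0\}$. In coordinates $(\rho,x')$ there, modulo a smooth density,
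\[
E\,dV_g=\Big(\int e^{i\rho\theta}e(x',\theta)\,d\theta\Big)d\rho\,dx',
\]
where $e$ is elliptic of order $\frac{n-3}2$, with principal part $e_0$.

Put $f_h=h^{\frac{n-3}2}\chi(x')\vartheta'(\rho/h)$, where $\chi,\vartheta$ are real test functions and $\chi$ has small support. As $h\to0$,
\[
(\square_{g^{(1)}}^{-1}f_h)(x)\longrightarrow\iint\chi(x')\,e_0(x',\theta)\,\widehat{\vartheta'}(-\theta)\,d\theta\,dx'.
\]
We choose $\chi,\vartheta$ so that the limit is $1$.

In the splitting of either manifold,
\[
\|f_h\|_{L^2_tH^k(\Sigma)}\le C_kh^{n/2-1-k},\qquad k\ge-1.
\]
For $k\ge0$ this is immediate. For $k=-1$, a null hypersurface is transversal to the slices, so there is a spatial vector field $X$ with $X\rho=1$. Then $f_h=h^{\frac{n-1}2}\chi\,X(\vartheta(\rho/h))$, and we integrate by parts.

Fix an integer $m>n/2$. On each slice set $\|u\|_h=\sum_{k\le m}h^{k-n/2}\|\nabla^ku\|_{L^2}$. All functions below are supported in a fixed compact subset of $M_0$. Rescaling the Sobolev and Moser inequalities \cite{Ta} in charts gives, uniformly in $h\le1$,
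\[
\|u\|_\infty\le C\|u\|_h,\qquad\|H(\cdot,u)\|_h\le C(\|u\|_\infty)\|u\|_h.
\]
Let $|r|\le|z|+1$ and $v=\square_g^{-1}(rf_h)$, in either manifold. Energy estimates give $\|v(t)\|_h\le C$. While the solution $u=v+v_1$ of \eqref{eq} with source $rf_h$ exists, they also give
\[
\|v_1(t)\|_h+\|\nabla v_1(t)\|_h\le C\int_{-\infty}^t\|H(\cdot,u)\|_h\,dt'.
\]
As long as $\|v_1\|_\infty\le1$, Gronwall's inequality bounds the left side by a constant. Then $\|\nabla v_1\|_\infty\le C$ and $\|v_1\|_{L^2}\le Ch^{n/2}$, so $\|v_1\|_\infty\le Ch^{n/(n+2)}$.

A smooth solution continues as long as it stays bounded. So for small $h$ the solution exists on $M_0$ in both manifolds, and $u^{(1)}_{rf_h}(x)=r+o(1)$ uniformly in $r$. The intermediate value theorem completes the proof.
\end{proof}

\section{Construction of the linear counterexamples}\label{cex}
The notation of this section is independent of the preceding ones.

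\subsection{Reflection operators}
Write $x=(t,y)\in\R^n$, with dual variable $\xi=(\tau,\eta)$, and let $\sigma$ be dual to $s$. Put
\[
P=-e^{-t}\square_{g_0}e^t=\Lambda^2-\p_s^2,\qquad\Lambda(\xi)=\big((1+i\tau)^2+|\eta|^2\big)^{1/2}.
\]
Here $\re\Lambda\ge1$ and $\re\Lambda\,\im\Lambda=\tau$. The inverse $G=P^{-1}$ is a Fourier multiplier of norm at most $1$, with kernel $(2\Lambda)^{-1}e^{-|s-s'|\Lambda}$ in $s$. It is the conjugated retarded fundamental solution. Differentiating in $s$ shows that $e^{-\delta\Lambda}$ is convolution with a distribution supported in $\{t\ge(|y|^2+\delta^2)^{1/2}\}$.

Call an operator \emph{causal} if its kernel is supported in $\{t-t'\ge|y-y'|\}$. For a set $\Omega=\{|t|+|y|<R_0\}$ put $\|A\|_\Omega=\|1_\Omega A1_\Omega\|$, using $L^2$ operator norms. Since $\Omega$ is causally convex,
\begin{equation}\label{hom}
1_\Omega AA'1_\Omega=1_\Omega A1_\Omega A'1_\Omega\qquad\text{for causal }A,A'.
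\end{equation}

Let $Q$ be a causal operator that acts in $x$ for each fixed $s$, with $\|Q\|\le\frac14$. Put
\[
T_Q=\sum_{k\ge0}Q(-GQ)^k,\qquad G_Q=(P+Q)^{-1}=G-GT_QG.
\]
Define $(U_sF)(s')=1_{s'>s}\,e^{-(s'-s)\Lambda}F$ and $U_s'u=\int_s^\infty e^{-(s'-s)\Lambda}u(s')\,ds'$. Suppose $Q$ vanishes for $s<s_1$. For $s\le s_1$, its \emph{reflection operator} is $B_Q(s)=U'_sT_QU_s$, which has norm at most $\frac16$. For $s,s'\le s_1$, the kernel of $G$ gives
\begin{equation}\label{refl}
\begin{gathered}
B_Q(s)=e^{-(s_1-s)\Lambda}B_Q(s_1)e^{-(s_1-s)\Lambda},\\
(G_Q-G)(s,s')=-(2\Lambda)^{-1}e^{-(s_1-s)\Lambda}B_Q(s_1)e^{-(s_1-s')\Lambda}(2\Lambda)^{-1}.
\end{gathered}
\end{equation}
Let $w$ be a small potential supported in $s_*<s<s_1$. The resolvent identity gives
\begin{equation}\label{update}
B_{Q+w}(s_*)=B_Q(s_*)+E_Q'S_Q(w)E_Q,\qquad S_Q(w)=\sum_{k\ge0}w(-G_Qw)^k,
\end{equation}
where $E_Q=(1-GT_Q)U_{s_*}$ and $E_Q'=U_{s_*}'(1-T_QG)$. On the layer $s_*<s<s_1$,
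\begin{equation}\label{E}
\begin{gathered}
(E_QF)(s)=\big(1-(2\Lambda)^{-1}B_Q(s)\big)e^{-(s-s_*)\Lambda}F,\\
E'_Qu=\int e^{-(s-s_*)\Lambda}\big(1-B_Q(s)(2\Lambda)^{-1}\big)u(s)\,ds.
\end{gathered}
\end{equation}

The main result of this section says that a weak reflector can be hidden.

\begin{prop}\label{hide}
Given $\Omega=\{|t|+|y|<R_0\}$, $C_0$, $k_0$ and $\eta_1>0$, there is $\epsilon_0>0$ with the following property. Let $W=W(s,D_x)$ be a family of causal Fourier multipliers that preserve real functions and vanish for $s\notin[1,2]$. Suppose
\[
|W|\le\epsilon_0,\qquad|\p_s^kW|\le C_0^{k+1}k!^{20}\quad(k\ge0).
\]
Then there are real $q_1,q_2\in C_0^\infty(\R^{1+n})$, supported in $\{0\le s\le1\}$ and with $\|q_j\|_{C^{k_0}}\le\eta_1$, such that $G_{q_1}f=G_{W+q_2}f$ on $\Omega\times\{s<0\}$ for all $f$ supported in this set.
\end{prop}

We build the potentials in layers that approach $s=0$. Each layer converts an incident wave into a high frequency wave travelling parallel to the layer. It guides this wave along a broken light ray and then converts it back. In this way a local potential imitates a nonlocal causal operator. The two potentials receive the same layer except for one sign, so the unwanted interactions cancel in the difference.

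\subsection{Oscillating potentials}
The stages are indexed by $N\ge N_0$, where $N_0$ is large. Put $p=20n$ and
\[
\lambda=e^{N^2},\qquad\omega=e^{N^{2p}},\qquad\eps=e^{-N^{2p+1/2}},\qquad K=N^{2p+1},\qquad\delta=\frac1{10N^2},
\]
adding a subscript $N$ when needed. Constants are independent of $N$, $N_0$ and $W$. As $N\to\infty$,
\begin{equation}\label{scales}
\lambda=\omega^{o(1)},\qquad\omega=\eps^{-o(1)},\qquad\eps_{N+1}=\eps_N\,\omega_N^{-o(1)}.
\end{equation}
A quantity is \emph{negligible} if it is $O(\eps^A)$ for every $A$. An example is $e^{-K}$.

Let $s_*=1/(N+1)$, and let $I_N$ be the middle third of $[s_*,1/N]$. Let $\Pi_N$ be the Fourier projection to $|\xi|\le e^{N^2+N}$. A \emph{cutoff} of stage $N$ is a real function, supported in a fixed bounded set, with $|\p^\alpha\chi|\le C(CN^9)^{|\alpha|}\alpha!^2$. Its Fourier transform is $O(\exp(-c(N^{-9}|\cdot|)^{1/2}))$.

Each integer $l$, called a \emph{level}, carries one null covector $\ell_l^\flat=(1,-\theta_l)\in\R^n$ with $|\theta_l|=1$. These will be chosen during the construction. A \emph{factor of stage $N$} is multiplication by $Ae^{i\Gamma\cdot x}$, where:
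\begin{itemize}
\item $A$ is the product of a constant of modulus at most $1$, a cutoff supported in $s\in I_N$, and one sine or cosine of frequency at most $\lambda$ in each coordinate;
\item $\Gamma$ is a sum of at most two covectors $\nu e^{l^2}\ell_l^\flat$ with $\nu\in\mathbb Z$, $|\nu|\le e^l$ and $N^p\le l<(N+1)^p$.
\end{itemize}
Consider a family consisting of $W$ and at most $\lambda_{N'}^C$ factors of each stage $N'$, $N_0\le N'\le N$. Assume that the sum of their norms is at most $\frac14$. A \emph{word} is an operator
\[
U'_{s_*}F_1GF_2\cdots GF_kU_{s_*}
\]
with each $F_i$ in the family. The sum of its covectors $\Gamma$ has the form $Z=\sum_lZ_le^{l^2}\ell_l^\flat$ with integers $Z_l$. The word is \emph{resonant} if $Z_l=0$ for all $l\ge N^p$.

\begin{lemma}\label{words}
Let $X$ be a sum of distinct words with coefficients of modulus at most $2$. Then $X-\Pi_NX\Pi_N$ is negligible. If no word in $X$ is resonant, then $X$ is negligible. This also holds for $N=N_0-1$, when the family is $\{W\}$.
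\end{lemma}
\begin{proof}
Words of length greater than $K$ have a negligible sum, so we discard them. With negligible total error, we truncate the Fourier transform of each amplitude $A$ to a ball of radius $C\lambda$. We likewise truncate the Fourier transform of $W$ in $s$.

Before truncating, we may replace $U_{s_*}$ by $\chi U_{s_*}$ and $U'_{s_*}$ by $U'_{s_*}\chi$. Here $\chi(s)$ is a cutoff equal to $1$ on $[\inf I_N,2]$ and supported in $[s_*+\delta,3]$. Put $a=\re\Lambda$. The frequencies $\xi$ with $a>K/\delta$ contribute $O(e^{-K})$. For the others, the Fourier transform of $\chi(s)e^{-(s-s_*)a}$ is negligible outside $[-\lambda,\lambda]$.

So we may restrict the frequency entering the word to $|\sigma+\tau/a|\le\lambda$, and the frequency leaving it to $|\sigma-\tau/a|\le\lambda$. Now $|\eta|^2=\tau^2(1-a^{-2})+a^2-1$. These two frequencies are therefore within $C\lambda$ of null covectors
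\[
\Xi=\tau(1,\theta),\qquad\Xi'=\tau'(1,\theta'),\qquad|\theta|=|\theta'|=1,
\]
whose $s$-components satisfy $\theta_s\le-\kappa$ and $\theta'_s\ge\kappa$, with $\kappa=\delta/K$. Since $G$ is a multiplier, a truncated word connects only frequencies for which
\[
|\Xi'-\Xi-(Z,0)|\le CK\lambda.
\]

Let $L$ be the largest level with $Z_L\ne0$, and put $Z_*=Z_Le^{L^2}\ell_L^\flat$. If there is no such level, put $L=0$ and $Z_*=0$. We have $|Z-Z_*|\le CKe^{L^2-L}$, so
\[
d:=|\Xi'-\Xi-(Z_*,0)|\le CK(\lambda+e^{L^2-L}).
\]
We claim that
\begin{equation}\label{vis}
|\tau|+|\tau'|\le4\kappa^{-2}d.
\end{equation}
If $\tau\tau'\ge0$, the $s$-component of $\Xi'-\Xi$ has modulus at least $\kappa(|\tau|+|\tau'|)$, which gives \eqref{vis}. If $\tau\tau'<0$, its $t$-component has modulus $|\tau|+|\tau'|$, while its $y$-component has length at most $\sqrt{1-\kappa^2}\,(|\tau|+|\tau'|)$. These two lengths are equal for the null covector $Z_*$, and \eqref{vis} follows.

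If $Z_*\ne0$, then \eqref{vis} gives $e^{L^2}\le|Z_*|\le N^C(e^{N^2}+e^{L^2-L})$. For large $N$ this forces $L\le N$. So every truncated word that is not resonant vanishes. For the remaining words, \eqref{vis} bounds both frequencies by $N^C\lambda\le e^{N^2+N}$.
\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Proposition \ref{hide}]
Put $\Omega_N=\{|t|+|y|<R_0+1/N\}$. At the start of stage $N$ we have operators $Q_1,Q_2$ that vanish for $s<1/N$. The operators $Q_1$ and $Q_2-W$ are real potentials, and are signed sums of factors of earlier stages. Writing $B_j=B_{Q_j}$, the inductive hypothesis is
\begin{equation}\label{ind}
\|B_1(1/N)-B_2(1/N)\|_{\Omega_N}\le\eps_N.
\end{equation}
We start with $Q_1=0$, $Q_2=W$ and $\epsilon_0=\eps_{N_0}$.

We shall add real potentials $w_+$ to $Q_1$ and $w_-$ to $Q_2$. They are signed sums of the same factors of stage $N$, and the sum of the $C^k$ norms of these factors will be at most
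\begin{equation}\label{size}
C_k\,\eps^{1/(n+1)}\omega^{n+2k+1}.
\end{equation}
By \eqref{scales}, this is summable in $N$ for each $k$. For large $N_0$, the family of all factors therefore satisfies the hypothesis of Lemma \ref{words}. Also $Q_1$ is as small as we wish in $C^{4n}$. We abbreviate $E_j=E_{Q_j}$, $E_j'=E'_{Q_j}$ and $S_j=S_{Q_j}$.

\textbf{Step 1: the correction.} Let $\beta(s)$ be $N^2$ times a cutoff supported in the middle third of $I_N$, with $\beta\ge0$ and $\int\beta=1$. Define
\[
\mathcal R(s)=\beta(s)\big(1-B_1(s)(2\Lambda)^{-1}\big)^{-1}\big(B_2(s)-B_1(s)\big)\big(1-(2\Lambda)^{-1}B_1(s)\big)^{-1}.
\]
By \eqref{refl} and \eqref{E},
\begin{equation}\label{exact}
E_1'\mathcal RE_1=B_2(s_*)-B_1(s_*).
\end{equation}
The operator $\mathcal R(s)$ is real, and $\|\mathcal R(s)\|_{\Omega_N}\le C\beta(s)\eps$ by \eqref{hom} and \eqref{ind}. Since $1/N-s\ge\delta$ on $I_N$, its kernel is supported in
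\begin{equation}\label{gap}
t-t'\ge(|y-y'|^2+\delta^2)^{1/2}.
\end{equation}

\textbf{Step 2: separation of variables.} Take a partition of unity in $x$ by cutoffs $\psi_\iota$ supported in lattice cubes of side $N^{-9}$. Keep those whose cubes meet $\Omega_{N+1}$. They are supported in $\Omega_N$, and their sum $\psi$ equals $1$ on $\Omega_{N+1}$. Discard the pairs $(\iota,\iota')$ with $\psi_\iota\mathcal R\psi_{\iota'}=0$. At most $CN^{18n}$ pairs remain.

Define $\mathcal R^\flat$ as $\mathcal R$, but with $B_j$ replaced by $\Pi_{N-1}B_j\Pi_{N-1}$. By Lemma \ref{words} at stage $N-1$, $\mathcal R-\mathcal R^\flat$ is negligible. The kernel of $\mathcal R^\flat$ has frequencies at most $\lambda'=e^{N^2-N}$ in $x$ and in $x'$. By \eqref{refl}, $\mathcal R^\flat/\beta$ is holomorphic in $s$ and bounded in norm within distance $c/\lambda'$ of $I_N$.

It follows that the derivatives of order $k\le K$ of the kernel of $\psi_\iota\mathcal R^\flat(s)\psi_{\iota'}$, in $(x,x',s)$, are bounded by $(N^C\lambda')^{k+n+1}$. Expand this kernel in a real Fourier series of period $2\pi$ in each variable. The terms with a frequency above $\lambda=e^N\lambda'$ have a negligible sum. Each coefficient is $O(\eps)$, by the bound on $\|\mathcal R(s)\|_{\Omega_N}$.

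Multiply the remaining terms by slightly wider cutoffs in $x$, $x'$ and $s$. We obtain
\begin{equation}\label{sharp}
\psi\mathcal R\psi=\mathcal R^\sharp+\text{negligible},\qquad\mathcal R^\sharp(s)\ \text{ with kernel }\ \sum_mc_m\,a_m(x,s)\,a_m'(x').
\end{equation}
There are at most $\lambda^C$ terms, and the $c_m$ are real with $|c_m|\le C\eps$. Each index $m$ belongs to one pair $(\iota,\iota')$. The functions $a_m,a_m'$ are real cutoffs times sines and cosines, and are supported within $CN^{-9}$ of the two cubes. Choose a cutoff $\chi_0(s)$ supported in $I_N$ and equal to $1$ on the supports of all $a_m$.

\textbf{Step 3: broken light rays.} Fix a pair, and let $v$ be the difference of the centers of its cubes. By \eqref{gap}, $v$ is future time-like, with Lorentzian length $|v|_0\ge cN^{-2}$.

Let $\theta^1,\dots,\theta^n$ be the unit vertices of a regular simplex in $\R^{n-1}$. Then $(|v|_0,0)=\frac{|v|_0}n\sum_k(1,\theta^k)$. Apply a boost taking $(|v|_0,0)$ to $v$. The boost and its inverse have norm at most $CN^2$. After normalizing time components, we get null vectors $\ell_k=(1,\theta_k)$ with
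\[
v=\sum_{k=1}^nr_k\ell_k,\qquad r_k\ge cN^{-4},\qquad\|(\ell_1,\dots,\ell_n)^{-1}\|\le CN^4.
\]
Let $m$ belong to this pair, and let $x,x'$ lie in the supports of $a_m,a_m'$. There is a unique broken ray from $x'$ to $x$ with successive directions $\ell_1,\dots,\ell_n$. As $x,x'$ vary, its vertices move by $O(N^{-5})$, while their times differ by at least $cN^{-4}$.

So we can choose cutoffs $\chi_k(x)$, $1\le k\le n-1$, equal to $1$ at all possible $k$th vertices, such that
\[
a_m',\ \chi_1,\ \dots,\ \chi_{n-1},\ a_m
\]
are supported in disjoint time intervals, in increasing order.

Assign distinct levels $l\in[N^p,N^p+CN^{18n}]$ to all the directions $\ell_k$ of all the pairs. The level of $\ell_k$ carries the covector $\ell_k^\flat=(1,-\theta_k)$. Choose positive integers $\nu_m$ satisfying no nontrivial integer relation $\sum e_m\nu_m=0$ with $\sum|e_m|\le n+1$. A greedy choice gives $\nu_m\le\lambda^C\le e^{N^p}$. With $l$ the level of the $k$th direction of the pair of $m$, put
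\[
\kappa_{m,k}=\nu_me^{l^2}=\omega^{1+o(1)},\qquad\zeta_{m,k}=\kappa_{m,k}\ell_k^\flat\quad(1\le k\le n).
\]
Put also $\zeta_{m,0}=\zeta_{m,n+1}=0$ and $\Gamma_{m,k}=\zeta_{m,k+1}-\zeta_{m,k}$ for $0\le k\le n$. With $\varrho=\eps^{1/(n+1)}$, define
\begin{gather*}
A_{m,n}=\varrho\,e^ta_m,\qquad A_{m,k}=\varrho\,\chi_k\chi_0\quad(1\le k\le n-1),\\
A_{m,0}=\tfrac14(-1)^n\varrho^{-n}c_m\,|\det(\ell_1,\dots,\ell_n)|\prod_{k=1}^n(2i\kappa_{m,k})\;e^{-t}a_m'\chi_0.
\end{gather*}
Let $F_{m,k}=A_{m,k}e^{i\Gamma_{m,k}\cdot x}$ and
\[
w_\pm=\sum_m2\re\Big(\pm F_{m,0}+\sum_{k=1}^nF_{m,k}\Big).
\]
The $F_{m,k}$ and their conjugates are factors of stage $N$, and \eqref{size} holds.

\textbf{Step 4: the surviving terms.} Expand $E_1'\big(S_1(w_+)-S_1(w_-)\big)E_1$ in the new factors. Terms with at least $n+2$ new factors have total norm $O(\|w_\pm\|^{n+2})$. By Lemma \ref{words}, the terms that are not resonant have a negligible sum.

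Consider a resonant term with at most $n+1$ new factors. Let $e_{m,k}$ be the number of occurrences of $F_{m,k}$ minus that of $\overline{F_{m,k}}$. Resonance means that
\[
\sum_m(e_{m,k-1}-e_{m,k})\nu_m=0
\]
for each pair and each $1\le k\le n$, the sum being over the indices of that pair. By the choice of the $\nu_m$, the number $e_{m,k}$ is independent of $k$.

If all $e_{m,k}$ vanish, then factors with $k=0$ occur an even number of times, and the term cancels between $w_+$ and $w_-$. Otherwise the term consists of $F_{m,0},\dots,F_{m,n}$ for one $m$, or of their conjugates. By causality it vanishes unless they act in this order. The surviving terms thus add up to $E_1'YE_1$, where
\[
Y=2\sum_m(Y_m+\overline{Y_m}),\qquad Y_m=(-1)^nA_{m,n}G_{Q_1}^{\zeta_{m,n}}A_{m,n-1}\cdots G_{Q_1}^{\zeta_{m,1}}A_{m,0}.
\]
Here $A^\zeta=e^{-i\zeta\cdot x}Ae^{i\zeta\cdot x}$, and $\overline{Y_m}$ has the conjugate kernel.

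For $\zeta=\kappa\ell^\flat$ we have $P^\zeta=P+2i\kappa(\ell\cdot\p_x+1)$. The inverse of $\ell\cdot\p_x+1$ is
\[
J_\ell u(x,s)=\int_0^\infty e^{-r}u(x-r\ell,s)\,dr.
\]
Both $J_\ell$ and $G^\zeta$ are multipliers of norm at most $1$, and $G^\zeta=(2i\kappa)^{-1}J_\ell(1-PG^\zeta)$. Hence $\|G^\zeta\|_{H^{k+2}\to H^k}\le C\kappa^{-1}$. Moreover $T_{Q_1}^\zeta$ is bounded on $H^k$ for $k\le4n$, uniformly in $\zeta$, because $Q_1$ is a small potential. From $G_{Q_1}^\zeta=G^\zeta-G^\zeta T_{Q_1}^\zeta G^\zeta$ we obtain
\[
\big\|G_{Q_1}^\zeta-(2i\kappa)^{-1}J_\ell\big\|_{H^{k+4}\to H^k}\le C\kappa^{-2},\qquad0\le k\le4n-4.
\]

Replace each $G_{Q_1}^{\zeta}$ in $Y_m$ by $(2i\kappa)^{-1}J_\ell$. The result is an integral over $r_1,\dots,r_n>0$ with weight $e^{-\sum r_k}$. Change variables to $x'=x-\sum r_k\ell_k$, so that $\sum r_k=t-t'$. By the choice of the amplitudes, the kernel is then exactly $\frac14c_ma_m(x,s)a_m'(x')$. Each of the first $4n$ derivatives of an amplitude costs a factor $\omega^{o(1)}$, and there are $\omega^{o(1)}$ indices $m$. Therefore
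\begin{equation}\label{Y}
\|Y-\mathcal R^\sharp\|_{H^{4n}\to L^2}\le\eps\,\omega^{-1+o(1)}.
\end{equation}

On $I_N$ we have $E_1\Pi_N=(1-GT_{Q_1})\chi U_{s_*}\Pi_N$, with $\chi$ as in the proof of Lemma \ref{words}. The right side maps $L^2$ to $H^{4n}$ with norm at most $\omega^{o(1)}$.

The operator $E_1'YE_1(1-\Pi_N)$ is negligible by Lemma \ref{words}. So is $\mathcal R^\sharp E_1(1-\Pi_N)$. This follows from \eqref{E}, since $B_1(s)(1-\Pi_N)$ and $(1-\Pi_N)a_m'$ are negligible. Hence \eqref{Y} gives
\[
\|E_1'(Y-\mathcal R^\sharp)E_1\|\le\eps\,\omega^{-1+o(1)}.
\]
By \eqref{hom}, \eqref{exact} and \eqref{sharp},
\begin{equation}\label{cancel}
\|B_1(s_*)-B_2(s_*)+E_1'YE_1\|_{\Omega_{N+1}}\le\eps\,\omega^{-1+o(1)}.
\end{equation}

\textbf{Step 5: the new error.} By \eqref{refl}, \eqref{E} and \eqref{ind}, the differences $G_{Q_1}-G_{Q_2}$, $E_1-E_2$ and $E_1'-E_2'$, restricted to $s\in I_N$, are $O(\eps)$ in $\|\cdot\|_{\Omega_N}$. So \eqref{hom} gives
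\[
\|E_1'S_1(w_-)E_1-E_2'S_2(w_-)E_2\|_{\Omega_N}\le C\eps\|w_-\|.
\]
Combining this with \eqref{update}, Step 4 and \eqref{cancel}, we find
\[
\|B_{Q_1+w_+}(s_*)-B_{Q_2+w_-}(s_*)\|_{\Omega_{N+1}}\le\eps\,\omega^{-1+o(1)}+C\eps\|w_-\|+C\max_\pm\|w_\pm\|^{n+2}.
\]
By \eqref{scales} and \eqref{size}, this is at most $\eps_{N+1}$ once $N_0$ is large. The induction is complete.

Let $q_1$ and $q_2$ be the sums of the $w_+$ and of the $w_-$ over all stages. By \eqref{size}, the sums converge in every $C^k$, and their $C^{k_0}$ norms tend to zero as $N_0\to\infty$. By \eqref{refl} and \eqref{ind}, the two inverses at stage $N$ differ by at most $\eps_N$ on $\Omega\times\{s<0\}$. Letting $N\to\infty$ proves the proposition.
\end{proof}

\subsection{A layered medium}
To change the conformal class, we show that a change of wave speed reflects like an operator $W$. Fix a nonzero function $b\ge0$, supported in $[3,4]$, with $|b^{(k)}|\le C^{k+1}k!^2$. Put $P_\epsilon=P+\epsilon b(s)(\p_t+1)^2$.

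\begin{lemma}\label{medium}
For small $\epsilon>0$ there is $W_\epsilon$ as in Proposition \ref{hide}, with $C_0$ independent of $\epsilon$ and $\sup|W_\epsilon|\to0$ as $\epsilon\to0$, such that the kernels of $P_\epsilon^{-1}$ and $G_{W_\epsilon}$ agree for $s,s'\le1$.
\end{lemma}
\begin{proof}
Put $z=1+i\tau$ and $Z(s)=\Lambda^2+\epsilon b(s)z^2$. Multiply $-u''+Zu=F$ by $\bar z\bar u$, integrate, and take real parts. This gives unique solvability, with $\|u\|_{H^1}\le|z|\|F\|_{H^{-1}}$ and $\|u\|_{L^2}\le\|F\|_{L^2}$. For $s,s'\le3$ the kernel of $P_\epsilon^{-1}$ has the form
\[
(2\Lambda)^{-1}\big(e^{-|s-s'|\Lambda}+\rho(\xi)e^{(s+s')\Lambda}\big).
\]
Thus $|\rho e^{6\Lambda}|\le C\langle\xi\rangle^C$, and $\rho\to0$ locally uniformly as $\epsilon\to0$. The wave speed is at most one, so $\rho e^{2s\Lambda}$ is real and causal for $s\le3$. We claim that, uniformly in $\epsilon\le1$,
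\begin{equation}\label{rho}
|\rho e^{4\Lambda}|\le Ce^{-c|\xi|^{1/20}}.
\end{equation}

This is clear unless $r=|\xi|$ is large and $\re\Lambda\le r^{1/20}$. In that case $|\tau|\ge r/2$, $\re Z\le-cr^{19/10}$ and $\im Z\ne0$. Let $w_0=\sqrt Z$, with $\re w_0>0$, and define
\[
d_m=\frac{w_m^2-w_m'-Z}{2w_0},\qquad w_{m+1}=w_m-d_m.
\]
Then $d_0=-Z'/(4Z)$ and $2w_0d_{m+1}=d_m'+d_m^2-2(w_m-w_0)d_m$.

At a fixed $s$, use the submultiplicative seminorms
\[
|F|_k=\sum_{l\le k}\frac{|F^{(l)}(s)|}{l!\,r^{l/2}},\qquad k\le k_1=\lfloor r^{1/8}\rfloor.
\]
They satisfy $|F'|_{k-1}\le r^{5/8}|F|_k$. The bounds on $b$ give $|Z-Z(s)|_{k_1}\le Cr^{3/2}$ and $|Z'|_{k_1}\le Cr^2$. Hence $|1/w_0|_{k_1}\le Cr^{-19/20}$ and $|d_0|_{k_1}\le Cr^{1/10}$. By induction, $|d_{m+1}|_{k_1-m-1}\le\frac12|d_m|_{k_1-m}$.

So $w=w_{k_1}$ equals $\Lambda$ outside $[3,4]$, and satisfies $\re w\ge-Cr^{1/10}$ and $|w^2-w'-Z|\le Cr^22^{-k_1}$. The function $\exp(-\int_3^sw)$ then solves the homogeneous equation up to an error $O(e^{-cr^{1/8}})$ supported in $[3,4]$. It equals $e^{-(s-3)\Lambda}$ for $s\le3$ and decays at $+\infty$. Remove the error by an $H^1$ correction. The value of the correction at $s=3$ is $\rho e^{6\Lambda}$, which proves \eqref{rho}.

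Let $\chi(s)$ be a Gevrey function of order two, equal to $1$ for $s\le1$ and to $0$ for $s\ge2$. Set
\[
W_\epsilon=\frac{(\chi''+2\Lambda\chi')\,\rho e^{2s\Lambda}}{1+\chi\rho e^{2s\Lambda}}.
\]
By \eqref{rho}, this tends uniformly to $0$ with $\epsilon$, and it satisfies uniform Gevrey bounds of order $20$. Expanding the denominator shows that it is real and causal. The decaying solution of $u''=(\Lambda^2+W_\epsilon)u$ is $e^{-s\Lambda}+\chi\rho e^{s\Lambda}$. For $s\le1$ this agrees with the decaying solution for $P_\epsilon$, so the kernels agree there.
\end{proof}

\section{Proof of the main results}\label{pf}
\begin{proof}[Proof of Theorem \ref{main}]
The set of $f$ such that $rf\in\mathcal S^{(1)}\cap\mathcal S^{(2)}$ for all $0\le r\le1$ is admissible. By Proposition \ref{focus}, applied to each manifold, the graphs of the corresponding solutions cover $D^{(j)}\times\R$. So \eqref{N} holds, and Theorem \ref{gen} gives the result.
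\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
A small ball $\U$ in a high $C^m$ norm is admissible. Let $x\in D^{(j)}$. The real or imaginary part of a beam along an incoming ray gives a real source $f_1$ with $\p_ru_{rf_1}(x)|_{r=0}\ne0$. So the graphs of the solutions $u_f$, $f\in\U$, cover a neighborhood of $(x,0)$. Again \eqref{N} holds, and Theorem \ref{gen} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
For (2), apply Proposition \ref{hide} with $\Omega$ large. Take for $W$ a small multiple of a Gevrey bump function of $s$ that is supported in $[1,2]$ and nonzero at $\frac32$. Put $q^{(1)}=-q_1$ and $q^{(2)}=-q_2-W$, and undo the conjugation by $e^t$.

For (1), let $\mathcal B_r$ be the Euclidean ball of radius $r$ about the origin. We first choose a source that produces a constant wave. Let $\theta(r)$ be smooth, equal to $0$ for $r\le-5R$ and to $1$ for $r\ge-4R$. The function
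\[
-\square_{g_0}\big(\theta(t-s)\,\theta(t+2R)\big)
\]
is supported in $\{-7R\le t\le-6R,\ s\le-R\}$. Multiply it by a compactly supported function equal to $1$ on $J^-(\mathcal B_{2R})\cap\{t\ge-7R\}$. This gives $f_*\in C_0^\infty(\{s<0\})$ that vanishes on $\mathcal B_{2R}$ and whose retarded solution for $-\square_{g_0}$ equals $1$ there. Choose $\Omega$ so that $\Omega\times\R$ contains $\supp f_*\cup\mathcal B_{2R}$.

Apply Proposition \ref{hide} to the operator $W_\epsilon$ of Lemma \ref{medium}. The potential $q_2$ is supported in $s\le1$. So the Neumann series shows that $(P_\epsilon+q_2)^{-1}=G_{W_\epsilon+q_2}$ for $s,s'<0$. Hence the retarded inverses of
\[
\mathcal P_1=-\square_{g_0}+q_1,\qquad\mathcal P_2=-\square_{g_0}+\epsilon b(s)\p_t^2+q_2
\]
agree on $\Omega\times\{s<0\}$.

Let $\varphi_j$ be the retarded solution of $\mathcal P_j\varphi_j=f_*$. Then $\varphi_1=\varphi_2$ on $V$, and $\mathcal P_j\varphi_j=0$ on $\mathcal B_{2R}$. Take $k_0$ large and $\eta_1,\epsilon$ small. Then $\varphi_j$ is as close to $1$ in $C^k(\mathcal B_{2R})$ as we wish. Using a fixed cutoff, modify $\varphi_j$ outside $\mathcal B_{3R/2}$ so that it equals $1$ outside $\mathcal B_{2R}$.

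Write $\mathcal P_j=-\p_\alpha A_j^{\alpha\beta}\p_\beta+q_j$. Since $n\ge2$, the equation
\[
|\det g^{(j)}|^{1/2}(g^{(j)})^{\alpha\beta}=\varphi_j^2A_j^{\alpha\beta}
\]
defines a metric $g^{(j)}$. The two metrics are close to $g_0$ in $C^k$ and agree on $V$. Their causal cones lie within those of $g_0$, so they are globally hyperbolic, and $J^+(V)\cap J^-(V)\subset\mathcal B_{3R/2}$. On this ball,
\[
-|\det g^{(j)}|^{1/2}\,\square_{g^{(j)}}u=\varphi_j\mathcal P_j(\varphi_ju).
\]
So the source-to-solution maps of the two metrics agree on $V$.

Finally, $g^{(1)}$ is conformal to $g_0$, and $g^{(2)}$ is conformal to
\[
-c(s)^2dt^2+ds^2+|dy|^2,\qquad c=(1+\epsilon b)^{-1/2}.
\]
This is the product of a flat space and a surface of curvature $-c''/c$. Such a product is conformally flat on an open set only if the curvature is locally constant there. This follows from the Cotton tensor when $n=2$, and from the Weyl tensor when $n\ge3$. But $c''/c$ vanishes outside $[3,4]$ and is not identically zero. Its derivative is therefore nonzero at some $s\in(3,4)$.
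\end{proof}

\end{document}
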